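\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\B}{\mathcal B}
\newcommand{\h}{\operatorname{h}}
\newcommand{\tU}{\widetilde U}

\title{Special matchings of arbitrary Bruhat intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the special matchings of any Bruhat interval of any Coxeter group. A matching is special if and only if it is an automorphism of the undirected Bruhat graph, and if and only if it computes the Kazhdan--Lusztig $R$-polynomials. This proves a conjecture of Gaetz and Gao, and establishes for all Coxeter groups a conjecture of Brenti known for lower intervals and for symmetric groups. We also classify special matchings recursively and extend the result to parabolic $R$-polynomials.
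\end{abstract}

\maketitle

\section{Introduction}

Much of the combinatorics of a Coxeter group is driven by one operation, the multiplication by a simple reflection. It gives the lifting property of Bruhat order and the recursion defining the $R$-polynomials, from which the Kazhdan--Lusztig polynomials are obtained \cite{KL}. The book \cite{BB} is a general reference for these topics.

Special matchings retain the order-theoretic content of this operation. Let $(W,S)$ be a Coxeter system, let $u<v$, and let $\lhd$ be the covering relation of Bruhat order. A special matching of $[u,v]$ is an involution $M$ of this interval such that
\begin{enumerate}
\item every $x$ covers or is covered by $M(x)$;
\item $M(x)\le M(y)$ whenever $x\lhd y$ and $y\ne M(x)$.
\end{enumerate}

The theory is complete for lower intervals, that is, for $u=e$. There, special matchings can replace simple reflections in the recursion for the $R$-polynomials. This was proved by Brenti for symmetric groups \cite{Br04}, and by Brenti, Caselli and Marietti \cite{BCM} and Delanoy \cite{Del} in general; see also the related work of du Cloux \cite{dC}. Caselli and Marietti \cite{CM17} classified the special matchings of lower intervals by means of left and right systems, and Marietti \cite{Ma} went on to treat the parabolic $R$-polynomials.

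Less is known when $u$ is arbitrary. Brenti conjectured in 2003 that the recursion holds for every special matching of every interval of a symmetric group (see \cite{Br03,CM26a}). Caselli and Marietti recently proved this by classifying the special matchings in type $A$ \cite{CM26a,CM26b}. They point out in \cite{CM26b} that, for arbitrary Coxeter groups, no characterization is available and the recursion is known only for lower intervals. Gaetz and Gao \cite{GG} proved that special matchings are automorphisms of the undirected Bruhat graph. They proved the converse for symmetric and right-angled groups, and conjectured it in general \cite[Conjecture 1.6]{GG}.

Our main result, Theorem \ref{main}, has no hypothesis on the group or on the interval. It says that a matching is special if and only if it is an automorphism of the undirected Bruhat graph, if and only if it preserves Kazhdan--Lusztig polynomials as a descent does, and if and only if it satisfies Brenti's recursion. It also parametrizes the special matchings by a rank by rank construction in which all choices are made inside dihedral intervals. The parabolic recursion for arbitrary intervals follows (Theorem \ref{parabolic}). Our classification is recursive: we do not obtain a closed formula in terms of factorizations, as \cite{CM17} does for $u=e$. Example \ref{example} shows that, already in type $B_3$, such a formula cannot come from lower intervals or from commutation with multiplication maps.

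For the polynomial statements we use the method by which OpenAI \cite{OAI} proved the Combinatorial Invariance Conjecture: one filters the stalks of a Braden--MacPherson sheaf edge by edge, and compares Hilbert series after localizing at planes of roots. Section \ref{kernels} presents that method in the form we need. The theorem of \cite{OAI} does not apply directly, since a special matching is not an isomorphism of posets. The new steps are in Section \ref{char}. We transport a reflection order along $M$, discard the matched edges, and bound the stalk at $x$ from above by the stalk at $M(x)$. The opposite bound, which in \cite{OAI} comes from exchanging the two intervals, comes here from the surjectivity of a restriction map.

\section{Notation, definitions and preliminaries}

We use the terminology of \cite{BB}. Throughout, $(W,S)$ is a Coxeter system with set of reflections $T$, and $I=[u,v]$ with $u<v$. Replacing $S$ by the support of $v$, we assume that $S$ is finite. We put $\ell(x,y)=\ell(y)-\ell(x)$.

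A \emph{matching} of $I$ is an involution $M$ satisfying condition (1) of the Introduction. An element $x$ is \emph{lower} if $x\lhd M(x)$, and \emph{upper} otherwise. We write $x^-$ and $x^+$ for the lower and the upper element of $\{x,M(x)\}$.

\begin{lem}\label{poset}
\begin{enumerate}
\item Bruhat intervals of length $2$ have four elements. Any two coatoms of $I$ are joined by a sequence of coatoms in which consecutive terms cover a common element of $I$.
\item Two distinct elements of $W$ have at most two common lower covers and at most two common upper covers.
\item A matching $M$ of $I$ is special if and only if, for every upper $y$, the only lower element covered by $y$ is $M(y)$.
\item If $M$ is special, then $x\mapsto x^-$ and $x\mapsto x^+$ are order preserving. In particular $M$ restricts to $[u,y]$ for every upper $y$.
\end{enumerate}
\end{lem}
Part (1) is thinness and a consequence of shellability \cite[\S 2.7]{BB}. Parts (2) and (3) are \cite[Proposition 3.2]{BCM} and \cite[Proposition 3.1]{CM17}. Part (4) is checked on covering relations using (3).

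The \emph{Bruhat graph} has an edge $x\to tx$, with \emph{label} $t$, whenever $t\in T$ and $x<tx$. Cycles, adjacency and automorphisms always refer to the underlying undirected graph. The graph of $I$ is the induced subgraph.

We set $P_{x,y}=R_{x,y}=0$ if $x\not\le y$. Recall that $\deg P_{x,y}<\ell(x,y)/2$ for $x<y$, and that \cite[\S 5.1]{BB}
\begin{align}
q^{\ell(x,y)}P_{x,y}(q^{-1})&=\sum_z R_{x,z}(q)P_{z,y}(q),\label{KL}\\
R_{x,y}(q^{-1})&=(-q)^{-\ell(x,y)}R_{x,y}(q).\label{sym}
\end{align}
Fix a reflection order $\prec$ on $T$. Dyer's formula (\cite{Dy93}, \cite[\S 5.3]{BB}) can be written as
\begin{equation}\label{dyer}
q^{\ell(x,y)}R_{x,y}(q^{-1})=\sum (1-q)^kq^{(\ell(x,y)-k)/2},
\end{equation}
where the sum is over the paths $x=x_0\to\dots\to x_k=y$ with increasing labels.

Let $V$ be the real reflection faithful representation of \cite[\S 3.1]{EW}, taken on the side containing the roots. Thus $t(\mu)=\mu-\langle\mu,\alpha_t^\vee\rangle\alpha_t$, and distinct reflections have non-proportional roots and non-proportional coroots. We write $\alpha_E$ for the root of the label of an edge $E$. A \emph{plane} is a subspace $\Pi\subseteq V$ spanned by two non-proportional roots. Let $W_\Pi$ be generated by the reflections with root in $\Pi$. We call the sets $W_\Pi x$ \emph{dihedral cosets}.

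\begin{pro}[Dyer \cite{Dy90,Dy91}]\label{cosets}
The group $W_\Pi$ is dihedral, and its reflections are the $t\in T$ with $\alpha_t\in\Pi$. Each coset $W_\Pi x$ has a unique shortest element $x_0$, and $g\mapsto gx_0$ identifies the labelled directed Bruhat graph of $W_\Pi$ with the subgraph induced on the coset.
\end{pro}

In this way each coset inherits a length $\ell_\Pi$ and an order $\le_\Pi$, and $w\le_\Pi z$ implies $w\le z$. Inside a coset, $w<_\Pi z$ if and only if $\ell_\Pi(w)<\ell_\Pi(z)$, and two elements are adjacent if and only if their lengths have opposite parity. It follows that
\begin{equation}\label{regular}
\#\{x\to w: w\le_\Pi z\}=\ell_\Pi(z)-\ell_\Pi(x)\qquad\text{for }x\le_\Pi z.
\end{equation}
Two edges with a common vertex lie in exactly one dihedral coset. For distinct $t_1,t_2\in T$, the image of $t_1t_2-1$ is the plane spanned by $\alpha_{t_1}$ and $\alpha_{t_2}$. Hence \emph{every $4$-cycle lies in a dihedral coset}. A vertex adjacent to two opposite vertices of a $4$-cycle therefore lies in the same coset.

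For an edge $E:x\to y$ and a plane $\Pi\ni\alpha_E$, put
\[
d(E)=\tfrac12(\ell(x,y)-1),\qquad d_\Pi(E)=\tfrac12(\ell_\Pi(y)-\ell_\Pi(x)-1).
\]
These are nonnegative integers. Sorting the edges that end at $x$ or at $y$ by planes gives
\begin{equation}\label{sum}
d(E)=\sum_{\Pi\ni\alpha_E}d_\Pi(E).
\end{equation}
If $F$ is a set of edges leaving $x$, let
\[
n^\Pi_x(F,z)=\#\{(x\to w)\in F: w\le_\Pi z\}.
\]
The following count is also used in \cite{OAI}.

\begin{lem}\label{count}
Let $E:x\to y$ have label $t$, let $\Pi\ni\alpha_E$, and let $y\le_\Pi z$. Let $F$ and $G$ be the sets of edges with label $\prec t$ leaving $x$ and $y$, respectively. Then $n^\Pi_x(F,z)=n^\Pi_y(G,z)+d_\Pi(E)$.
\end{lem}
\begin{proof}
We may assume that the coset is $W_\Pi$. Name its generators so that $a\prec aba\prec\dots\prec bab\prec b$. Write $j$ (respectively, $-j$) for the alternating word of length $j$ beginning with $a$ (respectively, $b$). If $ab$ has finite order $m$, compute modulo $2m$ with representatives $-m<j\le m$. The edge between $i$ and $j$ has label $i+j$. So the labels of the edges $x\to j$ increase first along the positive $j$ and then along the negative $j$, each taken in increasing order. Likewise, the edges leaving $y$ all have label $\succ t$ if $y$ is positive, and all have label $\prec t$ if $y$ is negative.

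Let $d=d_\Pi(E)$. If $y$ is positive, the two counts are $d$ and $0$. If $y$ is negative, by \eqref{regular} they are $\ell_\Pi(z)-\ell_\Pi(x)-(d+1)$ and $\ell_\Pi(z)-\ell_\Pi(y)$, which differ by $d$.
\end{proof}

Let $A=\operatorname{Sym}(V)$, with $V$ in degree $1$. For a finitely generated graded $A$-module $N$, let $\h(N)$ be its Hilbert series multiplied by $(1-q)^{\dim V}$. If $N$ is free, this is its graded rank. We write $f\sqsubseteq g$ if the Laurent series $(g-f)/(1-q)^{\dim V}$ has nonnegative coefficients.

Let $\B$ be the Braden--MacPherson sheaf on the Bruhat graph of $[e,v]$. It consists of graded $A$-modules $\B_x$ and $\B_E$, with maps $\rho_E:\B_x\to\B_E$ for both ends $x$ of $E$. A \emph{section} over a set of vertices is a tuple $(b_x)$ whose entries have equal images along each edge within the set. Let $U_x$ be the set of edges $x\to y$ with $y\le v$. For $F\subseteq U_x$ put
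\[
K_x(F)=\{b\in\B_x:\rho_E(b)=0\text{ for all }E\in F\}.
\]
We abbreviate $P_x=P_{x,v}(q)$ and $P_x^*=q^{\ell(x,v)}P_{x,v}(q^{-1})$.

\begin{thm}[Braden--MacPherson, Fiebig, Elias--Williamson]\label{sheaf}
\leavevmode
\begin{enumerate}
\item Each $\B_x$ is finitely generated and graded free. For $E:x\to y$ we have $\B_E=\B_y/\alpha_E\B_y$, and $\B_y\to\B_E$ is the quotient map.
\item Every section over an upper set of $[e,v]$ extends to a global section, and every element of $\B_x$ is the value of a global section.
\item $\h(\B_x)=P_x$ and $\h(K_x(U_x))=P_x^*$.
\end{enumerate}
\end{thm}
See \cite{BM}, \cite[Theorem 6.3, Corollary 6.5, Proposition 7.1]{Fi} and \cite[Theorem 1.1]{EW}. The statement with these normalizations is in \cite[\S 2]{OAI}. By (1) and (2), the map $\B_x\to\B_E$ is also surjective at the lower end of $E$.

\section{First combinatorial properties of special matchings}

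We first show that a small part of the definition of a special matching forces the rest, including injectivity.

\begin{defi}
A \emph{system for $I$} is a subset $L\subseteq I$ with a surjection $M:L\to I\setminus L$ such that
\begin{enumerate}
\item[S1.] $x\lhd M(x)$ for all $x\in L$;
\item[S2.] $M(c)\lhd M(x)$ for all $c,x\in L$ with $c\lhd x$.
\end{enumerate}
For $x\in L$ we put $\Sigma(x)=\{x\}\cup\{M(c):c\in L,\ c\lhd x\}$.
\end{defi}

\begin{thm}\label{systems}
Let $(L,M)$ be a system for $I$. For every $x\in L$, the set of coatoms of $[u,M(x)]$ is $\Sigma(x)$. The map $M$ is injective, and the involution extending it is a special matching. Every special matching of $I$ arises from exactly one system.
\end{thm}
\begin{proof}
We prove the first assertion by induction on $\ell(x)$, the case $x=u$ being clear. Since $c$ is the only element of $\Sigma(c)\cap L$, the induction hypothesis shows that $M$ is injective on the elements shorter than $x$. By S1 and S2, $\Sigma(x)$ consists of coatoms of $[u,M(x)]$. By Lemma \ref{poset}(1), it is enough to show that any $w\in I$ covered by one member of $\Sigma(x)$ is covered by two.

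Suppose $w\in L$. If $w\lhd M(c)$ with $c\in L$ and $c\lhd x$, then $w=c$ by induction. So $w\lhd x$ in any case, and both $x$ and $M(w)$ cover $w$.

Suppose $w=M(a)$ with $a\in L$. Then $a<x$. This is clear if $w\lhd x$, while $w\lhd M(c)$ gives $w\in\Sigma(c)$ and so $a\lhd c$. Let $b$ be either of the two middle elements of $[a,x]$. If $b\in L$, then $M(b)\in\Sigma(x)$ covers $w$ by S2. If $b=M(b')$, then $a\in\Sigma(b')\cap L$. Hence $b'=a$ and $b=w$, so $x$ covers $w$. The two choices of $b$ give two distinct members of $\Sigma(x)$, as required.

Thus $x$ is the only element of $L$ covered by $M(x)$. So $M$ is injective, and the matching is special by Lemma \ref{poset}(3). Conversely, a special matching restricted to its lower elements is a system.
\end{proof}

Consequently, all special matchings of $I$ are produced, once each, as follows. Go up through the ranks of $I$. Put in $L$ each element $x$ not yet used as a value, and choose as $M(x)$ any element of $I$ covering all of $\Sigma(x)$. Discard the run if there is none. A run that is not discarded needs no further verification. Constructions of this kind for lower intervals appear in \cite{dC,Del}, and the next statement is the analogue of \cite[Lemma 5.2]{BCM}. An interval is \emph{dihedral} if it is isomorphic to an interval of a dihedral group.

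\begin{cor}\label{rigid}
Two special matchings $M,N$ of $I$ coincide if they agree at every $x\lhd M(x)$ for which $[u,M(x)]$ is dihedral.
\end{cor}
\begin{proof}
Suppose $x$ is shortest with $M(x)\neq N(x)$. Then $x$ is lower for both matchings, and they have the same set $\Sigma(x)$. By Lemma \ref{poset}(2) and Theorem \ref{systems}, $[u,M(x)]$ has at most two coatoms. If it has two, then every element one rank below them is covered by both, so there are at most two such elements. Repeating the argument shows that $[u,M(x)]$ is dihedral, a contradiction.
\end{proof}

The ``only if'' part of the next result is due to Gaetz and Gao \cite{GG}; we include a proof for completeness. The ``if'' part is their conjecture.

\begin{thm}\label{auto}
A matching $M$ of $I$ is special if and only if it is an automorphism of the undirected Bruhat graph of $I$.
\end{thm}
\begin{proof}
Let $M$ be an automorphism and let $c\lhd x$ be lower. Then $M(c)$ and $M(x)$ are adjacent and $\ell(M(c),M(x))=1$. So S2 holds, and $M$ is special by Theorem \ref{systems}.

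Let $M$ be special and let $x\to y$ be an edge. We show by induction on $\ell(x,y)$ that $M(x)$ and $M(y)$ are adjacent. Their lengths have opposite parity, so it suffices to place them in one dihedral coset.

If $x\lhd y$, the claim is immediate unless $x$ is upper and $y$ is lower. In that case, let $w\ne y$ be the other middle element of $[x,M(y)]$. It is upper, so $M(x)\lhd M(w)\lhd y$. Then $x,y,M(w),w$ is a $4$-cycle. The element $M(x)$ is adjacent to $x$ and $M(w)$, and $M(y)$ is adjacent to $y$ and $w$. Both therefore lie in the coset of this cycle.

If $\ell(x,y)\ge3$, then \eqref{sum} gives a plane $\Pi$ with $\ell_\Pi(y)-\ell_\Pi(x)\geq3$. In $W_\Pi x$, let $a_1,a_2$ have $\Pi$-length $\ell_\Pi(x)+1$, and let $b_1,b_2$ have $\Pi$-length $\ell_\Pi(y)-1$. The induction hypothesis applies to the edges $x\to a_i\to b_j\to y$. So $M(a_1),M(b_1),M(a_2),M(b_2)$ is a $4$-cycle, and each of $M(x)$, $M(y)$ is adjacent to two opposite vertices of it.
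\end{proof}

A \emph{block} is the intersection of $I$ with a dihedral coset, provided that this intersection contains a $4$-cycle. Blocks are convex for $\le_\Pi$. They are the maximal complete bipartite subgraphs of $I$ with at least two vertices on each side, so automorphisms permute them. An edge is \emph{matched} if its ends are exchanged by $M$.

\begin{lem}\label{blocks}
Let $M$ be special and let $E:x\to y$ be an unmatched edge of $I$. Then $M(E)$ is directed from $M(x)$ to $M(y)$. Let $D_0$ be the block containing the $4$-cycle $x,y,M(y),M(x)$, and let $\Pi_0$ be its plane.
\begin{enumerate}
\item If $D\neq D_0$ is a block containing $E$, then $D$ and $M(D)$ contain no matched edge, and $M:D\to M(D)$ is an isomorphism of their dihedral orders.
\item $M(D_0)=D_0$, and $\{w\in D_0:w\le_{\Pi_0}z\}$ is $M$-stable for every upper $z\in D_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The direction of $M(E)$ follows from the definition if $x\lhd y$, and from lengths otherwise.

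Suppose that a block $D$ contains $c$ and $M(c)$. Any other $w\in D$ is adjacent to one of them, say $c$. The $4$-cycle $M(c),c,w,M(w)$ then shows that $M(w)\in D$. So $D$ is $M$-stable, and $D=D_0$ if $D$ contains $E$. This proves (1), because $M$ preserves the direction of unmatched edges, and the order of a block is generated by its edges.

In (2), the ends of a matched edge have consecutive $\Pi_0$-lengths by \eqref{sum}. So stability could fail only at some $w\neq M(z)$ with $\ell_{\Pi_0}(w)=\ell_{\Pi_0}(z)-1$ and $\ell_{\Pi_0}(M(w))=\ell_{\Pi_0}(z)$. Then $M$ would reverse the unmatched edge $w\to z$.
\end{proof}

\section{Kernels along a reflection order}\label{kernels}

This section does not involve matchings. Its method and results are, in substance, those of \cite{OAI}, where the localization along cosets is traced back to Dyer. We give proofs because we need Lemma \ref{edge} with arbitrary exponents and with its hypothesis imposed only at certain vertices.

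For a plane $\Pi$, let $A_\Pi$ be the localization of $A$ at the prime ideal generated by $\Pi$. The roots outside $\Pi$ are units of $A_\Pi$, and the positive roots in $\Pi$ are pairwise non-associate primes. A \emph{scalar section} on a subset of $W_\Pi x$ is a family $(f_w)$ in $A_\Pi$ with $f_w-f_{tw}\in\alpha_tA_\Pi$ along each edge of the subset.

\begin{lem}\label{interpolation}
If $x<_\Pi z$, every scalar section on $\{w:x<_\Pi w\le_\Pi z\}$ extends to the whole coset.
\end{lem}
\begin{proof}
Given an edge $\{y,ty\}$ of the coset, choose $\mu\in V$ fixed by $t$ and by no other reflection, and put $\sigma(gy)=g\mu-\mu$ for $g\in W_\Pi$. This is a scalar section with values in $V$. It vanishes exactly at $y$ and $ty$, since each element of $W_\Pi$ is of the form $t'$ or $t't$ with $t'\in T$. Any other vertex $w$ of the coset is adjacent to exactly one of $y,ty$, and $\sigma(w)$ is a nonzero real multiple of the root of that edge.

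The given set has $k=\ell_\Pi(z)-\ell_\Pi(x)$ elements of parity opposite to $x$, and $k-1$ of the same parity. List them as $w_1,\dots,w_{2k-1}$ with alternating parities. Suppose that a section $f$ vanishes at $w_1,\dots,w_{i-1}$. Then $f_{w_i}$ is divisible by the product $p$ of the roots of the edges from $w_i$ to these vertices. Multiply the sections $\sigma$ of the edges $\{w_1,w_2\},\{w_3,w_4\},\dots$ covering $w_1,\dots,w_{i-1}$, where the last edge is $\{w_{i-1},x\}$ if $i$ is even. The product is defined on the whole coset, vanishes at $w_1,\dots,w_{i-1}$, and is a nonzero real multiple of $p$ at $w_i$. Subtract a multiple of it from $f$ and continue.
\end{proof}

\begin{lem}\label{local}
Let $C$ be the intersection of a coset of $W_\Pi$ with $[e,v]$. There are a finite family $(z_i)$ in $C$ and bases $\{b_{i,x}:x\le_\Pi z_i\}$ of the modules $\B_x\otimes A_\Pi$, for $x\in C$, with the following property. For each edge $E:x\to y$ in $C$,
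\[
\rho_E(b_{i,x})=\begin{cases}\rho_E(b_{i,y})&\text{if }y\le_\Pi z_i,\\0&\text{otherwise.}\end{cases}
\]
\end{lem}
\begin{proof}
List $[e,v]$ by weakly decreasing length. Let $x\in C$, and assume that the construction has been made on $\Omega\cap C$, where $\Omega$ is the upper set of the elements listed before $x$. By Theorem \ref{sheaf}(2), $\B_x$ and the sections over $\Omega$ have the same image in $\bigoplus_{E\in U_x}\B_E$.

Localization kills $\B_E$ when $\alpha_E\notin\Pi$, so the sections over $\Omega$ split according to cosets. The summand for $C$ is the direct sum, over $i$, of the scalar sections on $\{w\in\Omega:w\le_\Pi z_i\}$. By Lemma \ref{interpolation}, the image of the $i$-th of these is a nonzero cyclic module, generated by the constant section $1$, if $x<_\Pi z_i$. Otherwise it is zero.

Lift these generators to elements $b_{i,x}$ of $\B_x\otimes A_\Pi$. As $A_\Pi$ is local, they are part of a basis. After subtracting combinations of the $b_{i,x}$, the remaining basis vectors map to zero. Give each of them a new index $i$, with $z_i=x$.
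\end{proof}

We fix these choices and call the elements $z_i$ \emph{$\Pi$-essential}.

\begin{lem}\label{edge}
Let $E:x\to y$ be in $U_x$, let $F\subseteq U_x\setminus\{E\}$ and $G\subseteq U_y$, and assume that $K_y(G)$ is free. Suppose that for the planes $\Pi\ni\alpha_E$ there are integers $k_\Pi$, almost all zero, such that
\[
n_x^\Pi(F,z)=n_y^\Pi(G,z)+k_\Pi\qquad\text{for all $\Pi$-essential }z\ge_\Pi y.
\]
Then, with $k=\sum_\Pi k_\Pi$,
\[
\h(K_x(F))-\h(K_x(F\cup\{E\}))\sqsubseteq(1-q)\,q^k\,\h(K_y(G)).
\]
If equality holds and $K_x(F)$ is free, then $K_x(F\cup\{E\})$ is free.
\end{lem}
\begin{proof}
Let $\bar A=A/(\alpha_E)$, and let $X$ and $Y$ be the images of $K_x(F)$ and $K_y(G)$ in the free $\bar A$-module $\B_E$. The left side of the inequality is $\h(X)$. Since $\alpha_E$ is a nonzerodivisor on $\B_{E'}$ for all $E'\in G$, we have $Y\cong K_y(G)/\alpha_EK_y(G)$. So $Y$ is free over $\bar A$, and $\h(Y)=(1-q)\h(K_y(G))$.

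For each plane $\Pi\ni\alpha_E$, let $\pi_\Pi$ span the image of $\Pi$ in $\bar A$. Put $f=\prod_\Pi\pi_\Pi^{k_\Pi}$, a homogeneous fraction of degree $k$. We claim that $X\subseteq fY$. As $fY$ is a free module over a factorial ring, this can be checked at each prime of height one. At a prime other than the $(\pi_\Pi)$, the fraction $f$ and the roots of the edges in $G$ are units, so $fY$ localizes to all of $\B_E$. At $(\pi_\Pi)$, Lemma \ref{local} shows that $X$ and $Y$ have bases
\[
\pi_\Pi^{\,n_x^\Pi(F,z_i)}\rho_E(b_{i,y})\qquad\text{and}\qquad\pi_\Pi^{\,n_y^\Pi(G,z_i)}\rho_E(b_{i,y}),
\]
respectively, indexed by the $i$ with $y\le_\Pi z_i$. The hypothesis gives the claim, and the inequality follows.

In case of equality, $X=fY$ has projective dimension one over $A$. If $K_x(F)$ is free, the kernel of $K_x(F)\to X$ is then graded and projective, hence free.
\end{proof}

For an initial section $J$ of $(T,\prec)$, let $U_x(J)$ be the set of edges in $U_x$ with label in $J$. Put
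\[
f_x(J)=\sum(1-q)^kq^{(\ell(x,y)-k)/2}P_y^*,
\]
summed over the paths $x=x_0\to\dots\to x_k=y\le v$, with $k\geq 0$, whose labels increase and are not in $J$. This depends only on $U_x(J)$. Clearly $f_x(T)=P_x^*$, while \eqref{dyer} and \eqref{KL} give $f_x(\emptyset)=P_x$. If $E:x\to y$ in $U_x$ has label $t$ and $J=\{t':t'\prec t\}$, then
\begin{equation}\label{step}
f_x(J)-f_x(J\cup\{t\})=(1-q)\,q^{d(E)}f_y(J).
\end{equation}

\begin{pro}\label{exact}
For all $x\le v$ and all initial sections $J$, the module $K_x(U_x(J))$ is free of graded rank $f_x(J)$.
\end{pro}
\begin{proof}
We use downward induction on $\ell(x)$. Let $E$, $t$, $J$ be as in \eqref{step}. By Lemma \ref{count}, we may apply Lemma \ref{edge} with $F=U_x(J)$, $G=U_y(J)$ and $k_\Pi=d_\Pi(E)$. By \eqref{sum} and \eqref{step}, imposing the condition at $E$ lowers $\h$ by at most $f_x(J)-f_x(J\cup\{t\})$, in the order $\sqsubseteq$. Summed over $E\in U_x$, both the actual drops and these bounds give $P_x-P_x^*$, by Theorem \ref{sheaf}(3). So each bound is attained. Freeness follows edge by edge, starting from $\B_x$.
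\end{proof}

\section{Characterization of special matchings}\label{char}

The following result is the main step towards our characterization.

\begin{thm}\label{stalks}
If $M$ is a special matching of $I=[u,v]$, then $P_{x,v}=P_{M(x),v}$ for all $x\in I$.
\end{thm}
\begin{proof}
Write $x'=M(x)$. For lower $x$, let $E_x$ be the matched edge $x\to x'$, and let $\beta_x$ be its root. For $x\in I$ and an initial section $J$, let $\varepsilon_x(J)=1$ if $x$ is lower and $E_x\in U_x(J)$, and let $\varepsilon_x(J)=0$ otherwise. Define
\[
g_x(J)=q^{-\varepsilon_x(J)}f_x(J),\qquad
\tU_x(J)=\{M(E):E\in U_{x'}(J),\ E\text{ unmatched}\}.
\]
By Lemma \ref{blocks}, $\tU_x(J)\subseteq U_x$, and $\tU_x(T)$ is the set of all unmatched edges in $U_x$. We prove the following for lower $x$, by downward induction on $\ell(x)$.
\begin{enumerate}
\item[(a)] $P_x=P_{x'}$ and $K_x(\{E_x\})=\beta_x\B_x$.
\item[(b)] For $c\in\{x,x'\}$ and all $J$, the module $K_c(\tU_c(J))$ is free of graded rank $g_{c'}(J)$.
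\end{enumerate}

\smallskip
\emph{Step 1: one unmatched edge.} Let $c\in\{x,x'\}$, and let $E:c\to y$ be an unmatched edge in $U_c$. Let $t$ be the label of $E'=M(E):c'\to y'$, and let $J=\{t':t'\prec t\}$. Put $F=\tU_c(J)$ and $G=\tU_y(J)$, and drop $J$ from the symbols $\varepsilon$. We claim that
\begin{equation}\label{transport}
\h(K_c(F))-\h(K_c(F\cup\{E\}))\sqsubseteq g_{c'}(J)-g_{c'}(J\cup\{t\}),
\end{equation}
and that in case of equality freeness passes from $K_c(F)$ to $K_c(F\cup\{E\})$.

Both $y$ and $y'$ are greater than $x$. So, by induction, $K_y(G)$ is free of graded rank $g_{y'}(J)$, and (a) holds for every lower $z\ge y$. By \eqref{step}, the right side of \eqref{transport} is
\[
(1-q)\,q^{\,d(E')-\varepsilon_{c'}+\varepsilon_{y'}}\,\h(K_y(G)).
\]
It thus suffices to verify the hypothesis of Lemma \ref{edge} with integers $k_\Pi$ whose sum is $d(E')-\varepsilon_{c'}+\varepsilon_{y'}$. Let $\Pi\ni\alpha_E$ and $D=W_\Pi c\cap I$, and let $z\ge_\Pi y$ be $\Pi$-essential. Note that $z\in D$. Let $D_0$ be the block through $c,y,y',c'$. There are three cases.

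\emph{$D$ is not a block.} Then $z=y$ and $\ell_\Pi(y)=\ell_\Pi(c)+1$, since otherwise the elements between $c$ and $z$ would contain a $4$-cycle. Both counts vanish, and we take $k_\Pi=0$.

\emph{$D$ is a block other than $D_0$.} Let $\Pi'$ be the plane of $M(D)$. By Lemma \ref{blocks}(1),
\[
n^\Pi_c(F,z)=n^{\Pi'}_{c'}(U_{c'}(J),z'),\qquad n^\Pi_y(G,z)=n^{\Pi'}_{y'}(U_{y'}(J),z'),
\]
and $y'\le_{\Pi'}z'$. By Lemma \ref{count} we may take $k_\Pi=d_{\Pi'}(E')$.

\emph{$D=D_0$.} We first show that $z$ is upper. If $z$ were lower, then $E_z$ would lie in $D_0$. A basis vector $b_{i,z}$ with $z_i=z$ would be killed by $\rho_{E_z}$ without being divisible by $\beta_z$, contradicting (a) for $z$. So $z$ is upper. By Lemma \ref{blocks}(2), $M$ permutes the elements of $D_0$ that are $\le_\Pi z$, and these include $c,c',y,y'$. Discarding the matched edges, we get
\[
n^\Pi_c(F,z)=n^{\Pi}_{c'}(U_{c'}(J),z)-\varepsilon_{c'},\qquad n^\Pi_y(G,z)=n^{\Pi}_{y'}(U_{y'}(J),z)-\varepsilon_{y'}.
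\]
By Lemma \ref{count} we may take $k_\Pi=d_\Pi(E')-\varepsilon_{c'}+\varepsilon_{y'}$.

The map $M$ is a bijection from the blocks containing $E$ to those containing $E'$, and $d_{\Pi'}(E')=0$ unless $\Pi'$ is the plane of one of the latter. So the $k_\Pi$ have the required sum, by \eqref{sum}.

\smallskip
\emph{Step 2: the lower element.} Take $c=x$. As $x'$ is upper, $g_{x'}=f_{x'}$. Summing \eqref{transport} over the unmatched edges in $U_x$ gives
\[
P_x-\h(K_x(U_x\setminus\{E_x\}))\sqsubseteq P_{x'}-P_{x'}^*.
\]
Next apply Lemma \ref{edge} to the edge $E_x$, with $F=U_x\setminus\{E_x\}$ and $G=U_{x'}$. The module $K_{x'}(G)$ is free by Proposition \ref{exact}. Since $x\lhd x'$, equations \eqref{regular} and \eqref{sum} show that the hypothesis holds with all $k_\Pi=0$. Hence
\[
\h(K_x(U_x\setminus\{E_x\}))-P_x^*\sqsubseteq(1-q)P_{x'}^*.
\]
Put $\delta=P_x-P_{x'}$ and $n=\ell(x,v)$. Adding the two inequalities, we obtain
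\begin{equation}\label{delta}
\delta(q)-q^n\delta(q^{-1})\sqsubseteq0.
\end{equation}
On the other hand, $\rho_{E_x}$ induces a surjection
\begin{equation}\label{onto}
\B_x/\beta_x\B_x\longrightarrow\B_{x'}/\beta_x\B_{x'},
\end{equation}
so $0\sqsubseteq(1-q)\delta$. If $\delta\neq0$, its lowest coefficient is therefore positive. Since $\deg\delta<n/2$, this is also the lowest coefficient of the left side of \eqref{delta}, a contradiction.

So $\delta=0$. Then \eqref{onto} is an isomorphism, which proves (a). Moreover \eqref{delta} is an equality, hence so is each instance of \eqref{transport} with $c=x$. Starting from $\B_x$ and imposing one edge at a time, we obtain (b) for $c=x$.

\smallskip
\emph{Step 3: the upper element.} Take $c=x'$. The root $\beta_x$ is a nonzerodivisor on $\B_E$ for each $E\in U_x\setminus\{E_x\}$. So (a) gives $K_x(F\cup\{E_x\})=\beta_xK_x(F)$ for all $F\subseteq U_x\setminus\{E_x\}$. By Proposition \ref{exact}, $f_x(J)$ is multiplied by $q$ when $J$ acquires the label of $E_x$, and hence $g_x(J)$ does not change. The right sides of \eqref{transport} therefore add up to
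\[
g_x(\emptyset)-g_x(T)=P_x-q^{-1}P_x^*=P_{x'}-P_{x'}^*.
\]
The left sides have the same sum, by Theorem \ref{sheaf}(3). So every instance is an equality, and (b) follows for $c=x'$.
\end{proof}

We now have all the parts of the main theorem.

\begin{thm}\label{main}
Let $(W,S)$ be any Coxeter system, let $u<v$ in $W$, and let $M$ be a matching of $[u,v]$. The following are equivalent.
\begin{enumerate}
\item $M$ is special.
\item $M$ is the matching associated with a system for $[u,v]$.
\item $M$ is an automorphism of the undirected Bruhat graph of $[u,v]$.
\item $P_{x,y}=P_{M(x),y}$ for all $x,y\in[u,v]$ with $M(y)\lhd y$.
\item For all $x,y\in[u,v]$ with $M(y)\lhd y$,
\[
R_{x,y}=\begin{cases}R_{M(x),M(y)}&\text{if }M(x)\lhd x,\\(q-1)R_{x,M(y)}+qR_{M(x),M(y)}&\text{if }x\lhd M(x).\end{cases}
\]
\end{enumerate}
A special matching is determined by its restrictions to the dihedral intervals $[u,y]$ with $M(y)\lhd y$.
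\end{thm}
\begin{proof}
The equivalence of (1), (2), (3) and the last assertion are Theorems \ref{systems} and \ref{auto} and Corollary \ref{rigid}.

Assume (1), and let $y$ be upper. By Lemma \ref{poset}(4), $M$ restricts to $[u,y]$. Theorem \ref{stalks} for this interval gives (4) when $x\le y$, and otherwise both sides vanish.

Assume (4), and write $x'=M(x)$. Let $x$ be lower and $y$ upper. Subtract $q$ times \eqref{KL} for $(x',y)$ from \eqref{KL} for $(x,y)$, and group the terms in matched pairs. This gives
\[
\sum_{z\text{ lower}}\big(R_{x,z}+R_{x,z'}-qR_{x',z}-qR_{x',z'}\big)P_{z',y}=0.
\]
The matrix $(P_{z',y})$, indexed by the upper elements, is unitriangular. So for all lower $x$ and $z$,
\[
R_{x,z}+R_{x,z'}=qR_{x',z}+qR_{x',z'}.
\]
Replacing $q$ by $q^{-1}$ and using \eqref{sym}, we also get
\[
qR_{x,z}-R_{x,z'}=-qR_{x',z}+R_{x',z'}.
\]
The sum of these two identities gives $R_{x',z'}=R_{x,z}$. The first then reads $R_{x,z'}=(q-1)R_{x,z}+qR_{x',z}$. This is (5).

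Assume (5). If an upper $y$ covered a lower $x\neq M(y)$, the recursion would give $R_{x,y}=0$, whereas $R_{x,y}=q-1$. So $M$ is special by Lemma \ref{poset}(3).
\end{proof}

We turn to the parabolic polynomials, which motivated \cite{CM17}. Let $H\subseteq S$, let $W^H$ be the set of minimal representatives of the cosets $wW_H$, and let $c^H$ be the representative of $cW_H$. For $\kappa\in\{-1,q\}$ and $y,z\in W^H$, Deodhar's parabolic $R$-polynomial satisfies \cite[Proposition 2.12]{Deo}
\begin{equation}\label{deodhar}
R^{H,\kappa}_{y,z}=\sum_{c\in yW_H}(-\kappa)^{\ell(y,c)}R_{c,z}.
\end{equation}
Following \cite{Ma}, a special matching $M$ is \emph{$H$-special} if $M(y)\in W^H$ for every upper $y\in W^H$. For $u=e$, the next result is the main theorem of \cite{Ma}. The idea of locating the cosets of $W_H$ inside an interval, in order to reduce to ordinary polynomials, also appears in \cite{BG}.

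\begin{thm}\label{parabolic}
Let $u<v$ be in $W^H$, and let $M$ be an $H$-special matching of $I=[u,v]$. For all $y,z\in I\cap W^H$ with $M(z)\lhd z$,
\[
R^{H,\kappa}_{y,z}=\begin{cases}
R^{H,\kappa}_{M(y),M(z)}&\text{if }M(y)\lhd y,\\
(q-1)R^{H,\kappa}_{y,M(z)}+qR^{H,\kappa}_{M(y),M(z)}&\text{if }y\lhd M(y)\in W^H,\\
(q-1-\kappa)R^{H,\kappa}_{y,M(z)}&\text{if }y\lhd M(y)\notin W^H.
\end{cases}
\]
\end{thm}
\begin{proof}
Put $F_y=yW_H\cap I$; only these elements contribute to \eqref{deodhar}. For $c\in I$, the element $c^H$ lies in $I$ and is the largest element of $W^H$ below $c$. Since $(c^H)^-\in W^H$, Lemma \ref{poset}(4) gives
\[
(c^H)^-\le(c^-)^H\le c^H.
\]
Hence $(c^-)^H$ is $c^H$ or $(c^H)^-$. So $c^H$ and $M(c)^H$ lie in the same orbit of $M$.

Let $y$ be lower with $M(y)\in W^H$. Then $F_y\cup F_{M(y)}$ is $M$-stable. Every $c\in F_y$ is lower, since otherwise $M(y)\le c^+=c$. So $M$ injects $F_y$ into $F_{M(y)}$. For $w\in W_H$, the relation $M(y)w\le v$ implies $yw\le v$, so $|F_{M(y)}|\le|F_y|$. Thus $M:F_y\to F_{M(y)}$ is a bijection that raises lengths by one. The first two cases now follow by applying Theorem \ref{main}(5) to each term of \eqref{deodhar}.

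Let $y$ be lower with $M(y)\notin W^H$. Then $F_y$ is $M$-stable. For lower $c\in F_y$, Theorem \ref{main}(5) and the identity $q=-\kappa(q-1-\kappa)$ give
\[
R_{c,z}-\kappa R_{M(c),z}=(q-1-\kappa)\big(R_{c,M(z)}-\kappa R_{M(c),M(z)}\big).
\]
Multiply by $(-\kappa)^{\ell(y,c)}$ and sum over $c$.
\end{proof}

For lower intervals, the recursion is proved in \cite{BCM} by comparing $M$ with a multiplication map that commutes with $M$ and differs from it at the top element. The last example shows that no such map need exist in general, and that the systems of \cite{CM17} do not account for all special matchings.

\begin{exa}\label{example}
Let $W$ be of type $B_3$, with $m_{r,s}=3$, $m_{s,c}=4$ and $m_{r,c}=2$. Let $u=srs$ and $v=srscsr$. The interval $[u,v]$ is Boolean, with atoms $srcs$, $rcsr$, $srsc$ and coatoms $srcsr$, $srscs$, $rscsr$. Taking the join with the first atom gives the special matching
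\[
u\leftrightarrow srcs,\qquad rcsr\leftrightarrow srcsr,\qquad srsc\leftrightarrow srscs,\qquad rscsr\leftrightarrow v.
\]
The descents of $v$, on either side, are $r$ and $s$. We have $sv=vs=M(v)$, whereas
\[
M(rv)=rcsr\neq rM(v),\qquad M(vr)=srsc\neq M(v)r.
\]

Suppose that a special matching $N$ of a lower interval extends $M$. As $scsr\lhd srcsr$, the element $N(scsr)$ is covered by both $scsr$ and $rcsr$, so it is $csr$. As $rscs\lhd srscs$, we get $N(rscs)=rsc$ in the same way. Now $scs$ is covered by $scsr$ and $rscs$, so $N(scs)$ is covered by $scs$, $csr$ and $rsc$. There is no such element.
\end{exa}

\end{document}
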